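\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=27mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{question}{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dA}{\,\mathrm{d}A}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\JJ}{\mathcal J}
\newcommand{\NN}{\mathcal N}
\newcommand{\GG}{\mathcal G}
\newcommand{\UU}{\mathcal U}
\newcommand{\RR}{\mathcal R}
\newcommand{\XX}{\mathcal X}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathbf T}
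\newcommand{\mm}{\mathfrak m}
\newcommand{\qq}{\mathfrak q}
\newcommand{\sk}{\mathfrak s}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diver}{div}

\title[Sharp Sobolev regularity for autonomous Beltrami equations]
{Sharp Sobolev regularity for autonomous Beltrami equations with large distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35J60, 30C62, 35B65}
\keywords{Autonomous Beltrami equation, higher integrability, area distortion, hodograph plane}

\begin{document}

\begin{abstract}
Let $\HH:\C\to\C$ be Lipschitz with constant $0<k<1$, and put $K=(1+k)/(1-k)$. Huang and Zhu proved that weak solutions of $f_{\bar z}=\HH(f_z)$ are of class $C^{1,\gamma}$ with $\gamma=3/(2K+1)$. We prove that, for all $K$ above an absolute constant, the Hessian of every solution lies locally in weak $L^p$ with $p=(2K+1)/(K-1)$. This exponent is optimal, and the result contains the H\"older theorem. For every $K>1$ we show that solutions belong to $W^{2,p}_{\loc}$ for some $p>2K/(K-1)$, which answers a question of Astala, Clop, Faraco, J\"a\"askel\"ainen and Koski, and we strengthen the H\"older theorem to a sharp Besov estimate.
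\end{abstract}
\maketitle

\section{Introduction}

The regularity of a planar $K$-quasiregular map can be measured in two ways. By Morrey's theorem \cite{Morrey}, the map is H\"older continuous with exponent $1/K$. By Astala's area distortion theorem \cite{Astala,AIM}, its differential is locally in weak $L^{2K/(K-1)}$. The first statement limits the concentration of energy near one point, and the second limits its concentration on an arbitrary set. The radial stretching is extremal for both. For more special elliptic equations the two questions can separate: extra structure may improve the H\"older exponent and leave the exponent of integrability unchanged \cite{BK,AFS}.

This paper concerns solutions $f\in W^{1,2}_{\loc}(\Omega,\C)$ of
\begin{equation}\label{eq:aut}
f_{\bar z}=\HH(f_z)\quad\text{a.e. in a domain }\Omega\subset\C,
\end{equation}
where $\HH:\C\to\C$ is Lipschitz with constant $k\in(0,1)$. Put
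\[
K=\frac{1+k}{1-k},\qquad \gamma=\frac3{2K+1},\qquad
p_K=2+\frac2{K-1},\qquad p_*=\frac2{1-\gamma}=2+\frac3{K-1}.
\]
The directional derivatives of $f$ are $K$-quasiregular, so $f\in C^{1,1/K}_{\loc}$ and $f\in W^{2,p}_{\loc}$ for $p<p_K$. Astala, Clop, Faraco, J\"a\"askel\"ainen and Koski \cite{ACFJK} discovered that the H\"older exponent can be improved. They also showed that $f_\gamma(z)=z^2|z|^{\gamma-1}$ solves an equation of the form \eqref{eq:aut}, and conjectured that this example is extremal. Huang and Zhu proved the conjecture.

\begin{theoremA}[{\cite[Theorem 1.1]{HZ}}]
Every solution of \eqref{eq:aut} belongs to $C^{1,\gamma}_{\loc}$. For $B(x,2R)\Subset\Omega$ and $r\le R$,
\[
\int_{B(x,r)}|D^2f|^2\dA\le C_k(r/R)^{2\gamma}\int_{B(x,2R)}|D^2f|^2\dA .
\]
\end{theoremA}

The corresponding problem for integrability was posed at the end of the introduction of \cite{ACFJK}, and is left open in \cite{HZ}.

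\begin{question}[Astala--Clop--Faraco--J\"a\"askel\"ainen--Koski]
Is $p_K$ the optimal exponent for the $W^{2,p}$ regularity of solutions of \eqref{eq:aut}?
\end{question}

We know of no earlier result beyond $p_K$ for general Lipschitz $\HH$. Martin \cite{Martin} treats a different question, the regularity of $W^{1,1}$ solutions when $\HH$ is linear at infinity. Since $|D^2f_\gamma|$ is a multiple of $|z|^{\gamma-1}$, the best possible conclusion is that $D^2f$ lies in weak $L^{p_*}$. Our main result proves this when $K$ is large.

\begin{theorem}\label{thm:main}
There is an absolute constant $K_0$ such that, for $K\ge K_0$, every solution of \eqref{eq:aut} satisfies
\[
D^2f\in L^{p_*,\infty}_{\loc}(\Omega),\qquad p_*=\frac{2K+1}{K-1}.
\]
In particular, $f\in W^{2,p}_{\loc}$ for all $p<p_*$, and this fails in general for $p=p_*$. If $f_z$ is injective near $\overline{B(x,8R)}\subset\Omega$, then, with an absolute constant $C$,
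\begin{equation}\label{eq:weak}
t^{p_*}\bigl|\{z\in B(x,R):|D^2f|>t\}\bigr|\le CK R^{2-p_*}\bigl(\diam f_z(B(x,8R))\bigr)^{p_*}
\qquad(t>0).
\end{equation}
\end{theorem}

Equivalently, $\int_E|D^2f|^2\dA\le C'|E|^\gamma$ for all measurable subsets $E$ of a compact set, with $C'$ depending on $f$ and the compact set. The decay in Theorem~A is the case in which $E$ is a disk. The constant $K_0$ comes from a compactness argument and we have not computed it. We expect Theorem~\ref{thm:main} to hold for all $K>1$, but we do not prove this. The next two theorems hold without restriction on $K$. The first answers the question above.

\begin{theorem}\label{thm:beyond}
For every $K>1$ there is $p>p_K$ such that all solutions of \eqref{eq:aut} belong to $W^{2,p}_{\loc}$.
\end{theorem}

The second says that $Df$ belongs locally to the Besov space $B^{\gamma+2/P}_{P,\infty}$, which embeds properly in $C^\gamma$.

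\begin{theorem}\label{thm:besov}
For every $K>1$ there is $P_0<\infty$ such that, for $P>P_0$, every solution of \eqref{eq:aut} satisfies
\[
\|Df(\cdot+e)-Df\|_{L^P(B(x,R))}\le C_{k,P}\,|e|^{\gamma+2/P}R^{-\gamma}\|D^2f\|_{L^2(B(x,2R))}
\]
whenever $B(x,2R)\Subset\Omega$ and $|e|\le R/2$. The exponent $\gamma+2/P$ is optimal.
\end{theorem}

These results pass to equations in divergence form.

\begin{corollary}\label{cor}
Suppose that $\mathbf A:\R^2\to\R^2$ satisfies $\mathbf A(0)=0$ and
\[
|\xi-\eta|^2+|\mathbf A(\xi)-\mathbf A(\eta)|^2\le(K+K^{-1})\langle\xi-\eta,\mathbf A(\xi)-\mathbf A(\eta)\rangle .
\]
Every $W^{1,2}_{\loc}$ solution of $\diver\mathbf A(\nabla u)=0$ belongs to $W^{2,p}_{\loc}$ for some $p>p_K$. If $K\ge K_0$, then $D^2u\in L^{p_*,\infty}_{\loc}$, and the exponent $p_*$ is optimal.
\end{corollary}

Let us outline the proof of Theorem~\ref{thm:main}. We measure energy by the null Lagrangian $|f_{zz}|^2-|f_{\bar z\bar z}|^2$, whose integral we call the mass. The theorem says that a definite fraction of the mass is left behind each time the difference quotients of $f_z$ double. If this fails for arbitrarily large $K$, there are almost extremal configurations, and we prove three facts about them. First, $\HH$ is almost affine at most scales, and mass cannot keep concentrating over an affine part of $\HH$. Hence the mass gathers near isolated points, around which $f$ resembles the cone $z^2/|z|$. Second, around one such point the monotone flux of \cite{HZ} gives the exact rate of decay. Almost extremality forces all mass lost beyond this rate to form further cones, with no waste. Third, this is impossible. In the plane of the variable $\zeta=f_z$, a cone corresponds to a disk whose boundary is wrapped by $\HH$ three times around a circle without change of length, and a $1$-Lipschitz map cannot keep all of its mass in such disks.

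The flux is due to Huang and Zhu \cite{HZ}, and our proofs of Theorems~\ref{thm:main} and~\ref{thm:besov} depend on it. Counting the non-affine scales of a Lipschitz function is an idea that goes back to Dorronsoro \cite{Dor}; we use the jump inequality of \cite{JSW}. Estimate \eqref{eq:super} is an elementary planar relative of the rigidity theorem in \cite{FJM}. Theorem~\ref{thm:beyond} rests on the quasiconcavity of the Burkholder functional, recently proved in \cite{Agazzi} after earlier work in \cite{AIPS}. Theorem~\ref{thm:besov} is analogous to the result of Carleson and Makarov \cite{CM} on Brennan's problem, and its proof follows the covering by energy drop in \cite{NV}.

Section~\ref{sec:prelim} collects the estimates on circles and the lemmas on Lipschitz maps. Theorem~\ref{thm:main} and Corollary~\ref{cor} are proved in Sections~\ref{sec:cones}--\ref{sec:end}, the corollary with the help of Theorem~\ref{thm:beyond}. Theorems~\ref{thm:beyond} and~\ref{thm:besov} are proved independently in Sections~\ref{sec:beyond} and~\ref{sec:besov}.

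\section{Preliminaries and the hodograph plane}\label{sec:prelim}

\subsection{Complex derivatives and the mass}
The letters $C$ and $c$ denote positive absolute constants, and other dependence is shown by subscripts. We write
\[
g=f_z,\quad h=f_{\bar z},\quad u=f_{zz},\quad v=f_{z\bar z},\quad w=f_{\bar z\bar z},\quad
|D^2f|^2=4(|u|^2+2|v|^2+|w|^2).
\]
By \cite[Proposition 8 and Lemma 9]{ACFJK}, $f\in W^{2,2}_{\loc}$, the map $g$ is $K$-quasiregular, and almost everywhere
\begin{equation}\label{eq:dir}
|\partial_eh|\le k|\partial_eg|\qquad\text{for all unit vectors }e .
\end{equation}
Let $J_g$ and $J_h$ be the Jacobians. The \emph{mass} is the measure
\[
\dd\mu=\JJ\dA,\qquad \JJ=J_g+J_h=|u|^2-|w|^2 .
\]
Averaging the square of \eqref{eq:dir} over $e$ gives $|v|^2+|w|^2\le k^2(|u|^2+|v|^2)$, and hence
\begin{equation}\label{eq:coerc}
|D^2f|^2\le2(K+K^{-1})\JJ .
\end{equation}
Put $M(x,r)=\mu(B(x,r))$ and $\osc(x,r)=\diam g(B(x,r))$. The maximum principle for $g$, applied on circles of radii between $r$ and $2r$, gives
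\begin{equation}\label{eq:osc}
\osc(x,r)\le\frac Cr\int_{B(x,2r)}|D^2f|\dA .
\end{equation}
For any $1$-Lipschitz map $\HH$ put $\mm=1+\det D\HH\in[0,2]$. If $g$ is injective, it is quasiconformal, and the change of variables $\zeta=g(z)$ gives
\begin{equation}\label{eq:hodo}
\mu(G)=\int_{g(G)}\mm\dA,\qquad M(x,r)\le2\pi\osc(x,r)^2 .
\end{equation}

Fix a center $x$, write $z=x+re^{i\vartheta}$, and let a prime denote $r\,\dd/\dd r$. Expand
\[
f(z)-f(x)-Df(x)(z-x)=r\sum_{m\in\mathbb Z}\phi_m(r)e^{im\vartheta}.
\]
Then $\sum_m(|\phi_m'|^2+(1+m^2)|\phi_m|^2)\le C\osc(x,r)^2$, and
\begin{equation}\label{eq:gh}
\begin{aligned}
g-g(x)&=\tfrac12\sum_m(\phi_m'+(1+m)\phi_m)e^{i(m-1)\vartheta},\\
h-h(x)&=\tfrac12\sum_m(\phi_m'+(1-m)\phi_m)e^{i(m+1)\vartheta}.
\end{aligned}
\end{equation}
Stokes' theorem gives, for almost every $r$,
\begin{equation}\label{eq:mass}
M(x,r)=\frac\pi2\sum_m m\bigl(|\phi_m'|^2+(m^2-1)|\phi_m|^2\bigr).
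\end{equation}
Let $\TT=r^{-1}\partial_\vartheta(g,h)\in\C^2$, so that $2|\TT|^2\le|D^2f|^2$. We write $\|\cdot\|$ for the norm in $L^2(\dd\vartheta)$. Given $m_0$, let $\Pi$ be the orthogonal projection that keeps the terms with $|m|\le m_0$ in \eqref{eq:gh}.

\subsection{The monotone flux}
Put $\kappa=1-k$, $b_m=r^{-\gamma}\phi_m$ and
\[
\TT_0=\tfrac i2\,b_2\,r^{\gamma-1}\bigl((3+\gamma)e^{i\vartheta},\,-3(1-\gamma)e^{3i\vartheta}\bigr).
\]
This is the value of $\TT$ for a constant multiple of $f_\gamma$. Define
\begin{align*}
\alpha_m&=(1+\gamma-m)\bigl(k(1+\gamma)-(2-k)m-2\bigr),&\beta_m&=2k(1+\gamma)-2m-2,\\
\tilde\alpha_m&=k(1+\gamma+m)(\gamma+m-1),&\tilde\beta_m&=2k(\gamma+m),
\end{align*}
\begin{align*}
F_m&=\kappa(m-2)\bigl(m+\tfrac{1+\gamma}2\bigr)\bigl(m^2-\gamma\kappa m-(1+\gamma)(1-\gamma k)\bigr),\\
G_m&=\kappa(m+1)^2-\gamma k\bigl((1+k)m+\kappa\bigr),\\
W(x,r)&=\frac\pi8\sum_m\Bigl(k(\tilde\beta_m-\beta_m)|b_m'|^2+2k(\tilde\alpha_m-\alpha_m)\Rea(b_m'\bar b_m)
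+(\tilde\alpha_m\tilde\beta_m-\alpha_m\beta_m)|b_m|^2\Bigr),\\
\DD&=\frac\pi2\sum_m\bigl(F_m|b_m|^2+G_m|b_m'|^2\bigr),\qquad
\NN=k^2|u|^2-|w-\kappa e^{2i\vartheta}v|^2 .
\end{align*}
The following facts are contained in Lemmas 2.4, 2.5, 3.2 and 3.3 and the proof of Theorem 1.2 of \cite{HZ}. Our $W$ and $\DD$ are $\pi/8$ times the functions $\mathcal W$ and $\DD$ there.

\begin{proposition}[Huang--Zhu]\label{prop:HZ}
We have $\NN\ge0$ and $\DD\ge0$. The function $W(x,\cdot)$ has a nonnegative, locally absolutely continuous representative, and
\[
W'=\DD+r^{2-2\gamma}\int_0^{2\pi}\NN\,\dd\vartheta .
\]
Moreover, $|D^2f|\le C_k|\TT|$ and
\[
r^{2-2\gamma}\|\TT-\TT_0\|^2\le C_k\DD,\qquad |b_2|^2\le C_k(W+\DD),\qquad
W(x,r)\le C_kr^{-2\gamma}\int_{B(x,4r)}|D^2f|^2\dA .
\]
\end{proposition}

We need a version that is uniform for large $K$ and that counts the mass at high density with coefficient one. Call $f$ \emph{normalized} if it is a solution near $\overline{B(0,8)}$ and $g$ is injective there.

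\begin{lemma}\label{lem:flux}
Let $K$ be large, and let $f$ be normalized with $\osc(0,8)\le2$. Fix $x\in B(0,1)$ and put $a=r^{\gamma-1}$. Then $\osc(x,r)\le Cr^\gamma$ for $r\le4$. There is a function $\sk\ge0$ on $B(x,1)$ such that, for $0<r_1\le r_2\le1$,
\begin{equation}\label{eq:F1}
r_1^{-2\gamma}M(x,r_1/2)+\int_{r_1<r<r_2}r^{-2\gamma}\sk\dA\le r_2^{-2\gamma}M(x,2r_2)+CK^{-1/2},
\end{equation}
and almost everywhere
\begin{gather}
(1-C\kappa)\JJ\le\sk+\kappa J_g+CKa|D^2f|,\label{eq:F2}\\
\kappa|\TT-\TT_0|^2\le C\sk,\qquad \JJ\le C\sk+C\kappa a^2 .\label{eq:F3}
\end{gather}
\end{lemma}

\begin{proof}
As $K\to\infty$ we have $\kappa\sim2/K$ and $\gamma=\frac34\kappa+O(\kappa^2)$. Hence $F_{\pm1}\ge c\kappa^3$ and, uniformly in $m$,
\[
F_m=(1+O(\kappa))\kappa(m-2)(m+\tfrac12)(m^2-1)\quad(m\ne\pm1),\qquad
G_m=(1+O(\kappa))\kappa(m^2+\tfrac m2+1).
\]
By \eqref{eq:gh}, the contribution of the mode $m$ to $r^{2-2\gamma}\|\TT-\TT_0\|^2$ is
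\[
\tfrac\pi2\bigl((m-1)^2|b_m'+(1+\gamma+m)b_m|^2+(m+1)^2|b_m'+(1+\gamma-m)b_m|^2\bigr),
\]
with the undifferentiated terms omitted when $m=2$. It is at most $C/\kappa$ times the $m$th term of $\DD$. For $|m|>K$ it equals $(1+O(\kappa))\,2/\kappa$ times that term. Take $m_0=\lfloor K\rfloor$ and define, with suitable absolute constants,
\[
\sk=\NN+\tfrac\kappa2(1-C\kappa)|\TT-\Pi\TT|^2+c\kappa|\Pi(\TT-\TT_0)|^2 .
\]
Then $r^{2-2\gamma}\int\sk\,\dd\vartheta\le W'$, and the first inequality in \eqref{eq:F3} holds.

The coefficients of $W$ are polynomials in $m$ of degrees $1$, $2$ and $3$ that depend smoothly on $k$. At $k=1$ the formula for $W$ reduces to \eqref{eq:mass}. Therefore
\begin{equation}\label{eq:WM}
\begin{aligned}
|W-r^{-2\gamma}M|&\le\frac CK\sum_m(1+|m|)\bigl(|b_m'|^2+(1+m^2)|b_m|^2\bigr)\\
&\le\frac CK\,r^{-2\gamma}\osc(x,r)\bigl(\osc(x,r)+r\|\TT\|\bigr).
\end{aligned}
\end{equation}
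By \eqref{eq:coerc} and \eqref{eq:hodo}, every interval $(\rho,2\rho)$ with $\rho\le2$ contains radii for which $r\|\TT\|\le CK^{1/2}\osc(x,2\rho)$. In particular $W(x,1)\le C$.

Let $\Theta=\sup_{r\le1}r^{-2\gamma}\osc(x,r)^2$, which is finite by Theorem~A. The first line of \eqref{eq:WM} and \eqref{eq:mass} give $|b_2|^2\le C(W+K\DD+\Theta/K)$, where the last term accounts for the modes $\pm1$. For $\rho\le r\le1$, the maximum principle yields
\[
\osc(x,\rho)^2\le Cr^2\|\TT\|^2\le Cr^{2\gamma}(W+K\DD+\Theta/K).
\]
If $\rho\le e^{-K}$, average over $\log r\in[\log\rho,\log\rho+K]$ and use $\gamma K\le\frac32$ and $\int_0^1\DD\,\dd r/r\le W(x,1)$. This gives $\rho^{-2\gamma}\osc(x,\rho)^2\le C+C\Theta/K$, a bound that is trivial for $\rho>e^{-K}$. Thus $\Theta\le C$. Now \eqref{eq:F1} follows by applying \eqref{eq:WM} at suitable radii in $(r_1/2,r_1)$ and $(r_2,2r_2)$.

Finally, $|r^{-1}\partial_\vartheta h|=|e^{2i\vartheta}v-w|$, and expanding the squares gives
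\[
\NN=k(kJ_g+J_h)-\kappa|r^{-1}\partial_\vartheta h|^2\ge k\JJ-\kappa J_g-\tfrac\kappa2|\TT|^2 .
\]
Since $|\Pi\TT|\le CK^2a$, we have $|\TT-\Pi\TT|^2\ge|\TT|^2-CK^2a|D^2f|$. Together with \eqref{eq:coerc} this proves \eqref{eq:F2}. Also $\kappa J_g\le C\kappa|D^2f||\TT|\le\frac14\JJ+C\kappa|\TT|^2$, so $\JJ\le4\NN+C\kappa|\TT|^2$. As $|\TT_0|\le Ca$, the second inequality in \eqref{eq:F3} follows.
\end{proof}

\subsection{Round disks}
Let $\HH$ be $1$-Lipschitz. A disk $D=B(\zeta_0,d)$ is \emph{$\eps$-round} if there are $h_0\in\C$ and $|\eta|=1$ such that
\[
\bigl|\HH(\zeta_0+de^{i\psi})-h_0-\tfrac d3\eta e^{3i\psi}\bigr|\le\eps d\qquad\text{for all }\psi .
\]
It is \emph{round} if this holds with $\eps=0$. For $|\xi|=1$ put
\[
\qq_\xi=|\HH_{\bar\zeta}-\xi|^2-|\HH_\zeta|^2=-\det D(\HH-\xi\bar\zeta).
\]
This is nonnegative because $|\HH_\zeta|+|\HH_{\bar\zeta}|\le1$. Both $\mm$ and $\qq_\xi$ are null Lagrangians, so their integrals are continuous under uniform convergence of $1$-Lipschitz maps. On an $\eps$-round disk, Stokes' theorem gives
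\begin{equation}\label{eq:round}
\int_D\mm\dA=\bigl(\tfrac43+O(\eps)\bigr)|D|,\qquad \int_D\qq_\xi\dA=\bigl(\tfrac23+O(\eps)\bigr)|D| .
\end{equation}

A disk $B$ in the $z$-plane is \emph{$\eps$-conical} for $f$ if there are $g_0,h_0\in\C$ and $\phi\ne0$ such that
\[
|g-g_0-3\phi e^{i\vartheta}|+|h-h_0+\phi e^{3i\vartheta}|\le\eps|\phi|\qquad\text{on }\partial B .
\]
If $g$ is injective and $\eps$ is small, then $g(B)$ lies between the disks with center $g_0$ and radii $(3\pm\eps)|\phi|$. We denote the smaller one by $D(B)$. It is $C\eps$-round, and $\mu(B)=(1+O(\eps))\int_{D(B)}\mm\dA$.

\begin{lemma}\label{lem:straight}
Let $\HH$ be $1$-Lipschitz and $|e|=|e'|=1$.
\begin{enumerate}
\item[(a)] Suppose that there are points $\zeta_1,\zeta_\pm$ with
\[
|\zeta_\pm-\zeta_1\mp100de|\le d/10,\qquad |\HH(\zeta_\pm)-\HH(\zeta_1)\mp100de'|\le d/10 .
\]
Then no disk $B(\zeta_0,d)$ with $|\zeta_0-\zeta_1|\le2d$ is $\frac1{10}$-round.
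\item[(b)] If $\HH(\zeta_1+te)=\HH(\zeta_1)+te'$ for all real $t$, then $\partial_e\HH=e'$ almost everywhere and there is no round disk.
\item[(c)] Two round disks of different radii are not internally tangent.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume $\zeta_1=\HH(\zeta_1)=0$. If $|\zeta_\pm\mp Le|\le\delta$ and $|\HH(\zeta_\pm)\mp Le'|\le\delta$, the inequalities $|\HH(\zeta_\pm)-\HH(\zeta)|\le|\zeta_\pm-\zeta|$ give
\[
|\langle\HH(\zeta),e'\rangle-\langle\zeta,e\rangle|\le2\delta+|\zeta|^2/L\qquad(|\zeta|\le L/2).
\]
In case (a), the right side is at most $3d/10$ on $\partial B(\zeta_0,d)$. If this disk were $\frac1{10}$-round, the function on the left would be within $d/10$ of a trigonometric polynomial whose first harmonic has amplitude $d$. Integrating against that harmonic gives $\pi d\le4(3d/10+d/10)$, which is false. In case (b), let $L\to\infty$ to obtain $\langle\HH(\zeta),e'\rangle=\langle\zeta,e\rangle$, which implies both claims.

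For (c), let the radii be $d_1<d_2$, and parametrize both circles counterclockwise by arc length $t$ from the common point. The distance between corresponding points is $\frac12(d_1^{-1}-d_2^{-1})t^2+O(t^3)$. Their images are unit speed curves of signed curvatures $3/d_1$ and $3/d_2$, and they have a common tangent by the Lipschitz condition. The distance between the images is therefore $\frac32(d_1^{-1}-d_2^{-1})t^2+O(t^3)$, a contradiction.
\end{proof}

The next lemma says that round disks are always surrounded by wasted mass.

\begin{lemma}\label{lem:waste}
Let $\HH_n$ be $1$-Lipschitz maps, and let $\GG_n$ be a family of disjoint disks that are $\eps_n$-round for $\HH_n$, where $\eps_n\to0$. Let $O$ be an open set with
\[
\int_{O\setminus\bigcup\GG_n}\mm_n\dA\to0 .
\]
If disks chosen from $\GG_n$ converge to a disk $D_0$ of positive radius, then $\partial D_0\cap O=\emptyset$.
\end{lemma}

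\begin{proof}
We first prove a rigidity estimate. If $\HH$ is $1$-Lipschitz, $B$ is a disk, and $\eps=|B|^{-1}\int_B\mm\dA$ is small, then there is $|\xi|=1$ with
\begin{equation}\label{eq:super}
\int_{\frac34B}\qq_\xi\dA\le C\eps^{13/10}|B| .
\end{equation}
Let $B$ be the unit disk. We have $|\HH_\zeta|\le1-|\HH_{\bar\zeta}|\le\mm$, so these functions have $L^q(B)$ norm at most $C\eps^{1/q}$. Write $\overline\HH=\Phi+\Psi$, where $\Psi$ is the Cauchy transform of $\overline{\HH_\zeta}\,1_B$ and $\Phi$ is holomorphic in $B$. The $L^q$ bounds for the Cauchy and Beurling transforms give, on $B$,
\[
\|\Psi\|_{L^2}+\|D\Psi\|_{L^{5/4}}\le C\eps^{4/5},\qquad \|D\Psi\|_{L^2}\le C\eps^{1/2}.
\]
Hence $|\dd\Phi/\dd\zeta|-1$ has $L^{5/4}$ norm at most $C\eps^{4/5}$. By normal families, $|\dd\Phi/\dd\zeta|$ is uniformly close to $1$ on $\frac{15}{16}B$. Its logarithm is harmonic there, so $\dd\Phi/\dd\zeta=\bar\xi+O(\eps^{4/5})$ on $\frac78B$ for some $|\xi|=1$. On $\frac78B$, the map $\psi=\HH-\xi\bar\zeta-\text{const}$ thus satisfies $\|\psi\|_{L^2}\le C\eps^{4/5}$ and $\|D\psi\|_{L^2}\le C\eps^{1/2}$. Integrating $\qq_\xi=-\det D\psi\ge0$ against a cutoff proves \eqref{eq:super}.

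Now suppose that $O$ meets $\partial D_0$. We may assume that $O$ is bounded and, after adding constants, that $\HH_n\to\HH$ locally uniformly. Order the disks of $\GG_n$ that meet $O$ by decreasing radius. Along a subsequence, each of them converges to a round disk or a half-plane, or has radius tending to zero. The limit sets are disjoint. Choose $p\in\partial D_0\cap O$ outside the closures of the countably many other limit sets. After shrinking $O$ to a disk centered at $p$, no limit half-plane meets $O$.

Call a disk $B\subset O\setminus\overline{D_0}$ of radius $\rho$ \emph{fine} if every limit disk meeting it has diameter at most $\rho/10$. In that case, for large $n$, every member of $\GG_n$ meeting $\frac12B$ lies in $\frac34B$. By \eqref{eq:round} and $\qq_\xi\ge0$, we obtain in the limit
\begin{equation}\label{eq:fine}
\int_{\frac12B}\mm\dA\le3\int_{\frac34B}\qq_\xi\dA\qquad\text{for all }|\xi|=1 .
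\end{equation}
Suppose that $B$ is fine and that the mean of $\mm$ on $B$ is below a small absolute constant. By \eqref{eq:super} and \eqref{eq:fine}, the mean on $\frac12B$ is at most half as large. Also $\frac12B$ is fine, because a limit disk $D$ meeting it lies in $B$ and has $\frac43|D|\le\int_B\mm\dA$. By iteration, the means of $\mm$ on $2^{-i}B$ tend to zero.

Let $\zeta\to p$ from outside $\overline{D_0}$, and put $\rho=\dist(\zeta,D_0)$ and $B=B(\zeta,\rho)$. Let $e$ be the unit tangent of $\partial D_0$ at $p$ and $e'$ that of its image. Every blow-up of $\HH$ at points of $\partial D_0$ tending to $p$ satisfies the hypothesis of Lemma~\ref{lem:straight}(b). The limit disks meeting $B$ have diameters tending to zero, by the choice of $p$. These diameters are $o(\rho)$, since otherwise a blow-up at the scale of such a disk would have a round disk. So $B$ is eventually fine. A blow-up at scale $\rho$ has $\partial_e\HH=e'$, and hence $\qq_\xi=0$ for $\xi=ee'$. By \eqref{eq:fine}, the mean of $\mm$ on the fine disk $\frac12B$ tends to zero.

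The iteration and Lebesgue's theorem now show that $\mm=0$ almost everywhere near $p$ outside $D_0$. There $\HH_\zeta=0$ and $|\HH_{\bar\zeta}|=1$, so $\HH$ is an affine isometry. This is impossible, since $\HH$ triples the curvature of $\partial D_0$.
\end{proof}

\subsection{Flat scales}
Fix $L\ge2$ and $\zeta\in\C$. An interval of scales $s>0$ is \emph{short} if the ratio of its endpoints is at most $2$. It is \emph{flat} if there is one real-linear map $A$ with $\|A\|\le1$, its slope, such that the oscillation of $\HH-A$ on $B(\zeta,Ls)$ is at most $s/L$ for all $s$ in the interval.

\begin{lemma}\label{lem:jump}
Let $\HH$ be $1$-Lipschitz and let $O$ be an open set of finite area. There is a function $\mathfrak n$ with $\int_O\mathfrak n\dA\le C_L|O|$ such that, for almost every $\zeta\in O$, the set $\{s:B(\zeta,4Ls)\subset O\}$ is a disjoint union of at most $\mathfrak n(\zeta)$ intervals, each short or flat.
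\end{lemma}

\begin{proof}
By the Arzel\`a--Ascoli theorem, there are $\delta>0$ and finitely many nonnegative $\varphi^i\in C_c^\infty(B(0,2L))$ of integral one with the following property. If $\HH_1$ is $1$-Lipschitz, $\|A\|\le1$, and $|\int\varphi^iD\HH_1\dA-A|\le2\delta$ for all $i$, then $\HH_1-A$ has oscillation at most $1/(2L)$ on $B(0,L)$. Put $F=1_OD\HH$ and
\[
A^i_l(\zeta)=\int\varphi^i(\eta)F(\zeta+2^l\eta)\dA(\eta),\qquad l\in\mathbb Z .
\]
Plancherel's theorem gives $\sum_l\|A^i_l-A^1_l\|_{L^2}^2\le C_L|O|$. So the number of $l$ with $\max_i|A_l^i-A_l^1|>\delta$ has integral at most $C_L|O|$. The same bound holds for the number of jumps of size greater than $\delta$ in the sequence $l\mapsto A^1_l(\zeta)$. This is the $L^2$ jump inequality for dyadic dilates of a smooth compactly supported kernel \cite[Theorem 1.1]{JSW}. Each exceptional $l$ gives a short interval $(2^{l-1},2^l]$. The other values of $l$ split greedily into runs on which $A_l^1$ stays within $\delta$ of its first value, and each run gives a flat interval.
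\end{proof}

\begin{lemma}\label{lem:linear}
For each real-linear $A$ with $\|A\|\le1$ there is a linear map $\LL_A$ on Hessians with the following property. Let $f_n$ be solutions, with any constants $k_n<1$, on a disk or square $G$. Suppose that $Df_n$ is uniformly bounded, that $f_n\rightharpoonup f$ in $W^{2,3/2}(G)$, and that the oscillation of $h_n-Ag_n$ on $G$ tends to zero. Then $\mu_n$ converges weakly in $G$ to $|\LL_A(D^2f)|^2\dA$.
\end{lemma}

\begin{proof}
On the space of Hessians satisfying $Dh=A\,Dg$, the quadratic form $\JJ$ equals $(1+\det A)J_g$, and it is also the average over $e$ of $|\partial_eg|^2-|\partial_eh|^2$. It is therefore nonnegative, and we can write it there as $|\LL_A(\cdot)|^2$ with $\LL_A$ linear. Since $Df_n\to Df$ in $L^3$, the measures $\mu_n$ converge to the distributional Jacobian $\mu_\infty=J_g+J_h$ of the limit. The mollifications $f*\varphi_\delta$ have Hessians in the space above, so their masses are $|\LL_A(D^2f)*\varphi_\delta|^2\dA$. These converge to $\mu_\infty$ as $\delta\to0$. Hence $\LL_A(D^2f)\in L^2_{\loc}$, and $\mu_\infty$ has the stated form.
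\end{proof}

\subsection{Stopping radii}
Let $f$ be normalized and $\lambda\ge\osc(0,8)$. For $y\in B(0,2)$ put
\[
r_\lambda(y)=\sup\{r\le1:\osc(y,r)\ge\lambda r\},\qquad\sup\emptyset=0 .
\]
Then $\osc(y,r)\le\lambda r$ for $r_\lambda\le r\le6$, with equality at $r=r_\lambda$, and $r_\lambda\ge2r_{2\lambda}$. We call $(f,E,\lambda,t)$ \emph{admissible} if moreover $t\ge\lambda$ and $E\subset B(0,1)$ is a measurable set of points at which $g$ is differentiable with $\|Dg\|>t$. Put
\[
U_\lambda(E)=\bigcup_{x\in E}B(x,r_\lambda(x))\supset E .
\]

\begin{lemma}\label{lem:stop}
Write $\lambda_j=2^j\lambda$, $r_j=r_{\lambda_j}$ and $U_j=U_{\lambda_j}(E)$, and let $j\ge1$. If $y\in U_{j+1}$, then $r_j(y)>0$ and $B(y,r_j(y))\subset U_{j-1}$. Also $|g(U_j)|\le C\lambda_j^2|U_j|$, and for $q\in\{0,1,\frac32\}$,
\begin{equation}\label{eq:max}
\sum_{j\ge1}\lambda_j^{2-q}\int_{U_j}|D^2f|^q\dA\le C\int_{U_0\cap\{|D^2f|>c\lambda\}}|D^2f|^2\dA .
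\end{equation}
\end{lemma}

\begin{proof}
If $y\in B(x,r_{j+1}(x))$ with $x\in E$, then $\osc(y,2r_{j+1}(x))\ge2\lambda_jr_{j+1}(x)$, so $r_j(y)>2|x-y|$. Therefore $B(y,r_j(y))\subset B(x,2r_j(y))$, which in turn gives $2r_j(y)\le r_{j-1}(x)$. The bound for $|g(U_j)|$ follows from Vitali's covering lemma.

Let $F$ be the restriction of $|D^2f|$ to the set on the right of \eqref{eq:max}, and let $F^*$ be its uncentered maximal function. Since $B(x,2r_j(x))\subset U_0$ for $x\in E$, \eqref{eq:osc} gives $F^*\ge c\lambda_j$ on $U_j$ if $c$ is small. Hence the left side of \eqref{eq:max} is at most $C\int(F^*)^2\dA\le C\int F^2\dA$.
\end{proof}

\section{Proofs of the main results}

Put $\sigma=p_*-2=3/(K-1)$, and note that $\sigma(1-\gamma)=2\gamma$. For $\tau\ge1$ let $V(K,\tau)$ be the least constant $V$ such that
\begin{equation}\label{eq:V}
t^\sigma\mu(E)\le V\lambda^\sigma\mu(U_\lambda(E))
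\end{equation}
for all $k$-Lipschitz $\HH$ and all admissible data with $t\le\tau\lambda$. Clearly $V(K,\tau)\le\tau^\sigma$. Theorem~\ref{thm:main} will follow from a bound independent of $\tau$.

\begin{proposition}\label{prop:V}
There are absolute constants $K_0$ and $C$ such that $V(K,\tau)\le C$ for all $K\ge K_0$ and $\tau\ge1$.
\end{proposition}

Suppose that this is false. Then there are $K=K_n\to\infty$ and $\tau=\tau_n$ with $V=V(K_n,\tau_n)\to\infty$. In Sections~\ref{sec:cones} and~\ref{sec:center} we suppress the index $n$, pass to subsequences freely, and let $o(1)$ refer to $n\to\infty$. A sequence of admissible data with $\mu(E)>0$ and $t\le\tau\lambda$ is \emph{almost extremal} if \eqref{eq:V} is an equality up to a factor $1+o(1)$. For such data $(t/\lambda)^\sigma\to\infty$. We also use freely the rescalings $f\mapsto\alpha f(y+\beta z)$ with $\alpha,\beta>0$, which preserve $k$.

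\subsection{Decomposition into cones}\label{sec:cones}

\begin{proposition}\label{prop:cones}
For almost extremal data there are a number $\lambda'\in[\lambda,e^{o(K)}\lambda]$ and disjoint $o(1)$-conical disks $B_i=B(y_i,\rho_i)\subset U_\lambda(E)$ such that
\[
\sum_i\mu(B_i)\ge(1-o(1))\,\mu(U_\lambda(E)).
\]
Uniformly in $i$, we have $\mu(\delta B_i)\ge(1-o(1))\mu(B_i)$ for every fixed $\delta>0$, and
\begin{equation}\label{eq:levels}
\lambda\rho_i\le2\osc(y_i,\rho_i),\qquad \osc(y_i,r)\le\lambda'r\quad(\rho_i\le r\le6).
\end{equation}
\end{proposition}

\begin{proof}
Fix a small $\eps>0$. We construct such a family for large $n$ with errors $C\eps^{1/4}$ in place of $o(1)$, with $\delta=\eps$, and with $\lambda'\le2^{\eps K}\lambda$. A diagonal argument then gives the proposition. We use the notation of Lemma~\ref{lem:stop}, normalize $\mu(U_0)=1$, and put $N=\lfloor\eps K\rfloor$ and $s_j(y)=\lambda_jr_j(y)=\osc(y,r_j(y))$. The numbers $s_j(y)$ are nonincreasing in $j$.

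\step{Step 1: a random point and level.}
By \eqref{eq:V} at the level $\lambda_N$ and almost extremality, $\mu(U_N)\ge(1-o(1))2^{-\sigma N}\ge1-3\eps$. Hence \eqref{eq:coerc} gives
\begin{equation}\label{eq:budget}
\int_{U_0\setminus U_N}|D^2f|^2\dA\le(6\log2+o(1))N .
\end{equation}
The right side of \eqref{eq:max} is at most $CK$.

Choose $y\in U_N$ at random according to $\mu$, and independently choose $j$ uniformly in $\{1,\dots,N\}$. We ignore $o(N)$ values of $j$ at both ends. The disks $B(y,16r_j)$ lie in $U_{j-5}$, and $M(y,80r_j)\le Cs_j^2$ by \eqref{eq:hodo}. Vitali's lemma therefore gives, for any measure $\nu$ and $\theta>0$,
\begin{align}
\mu\{y\in U_N:\nu(B(y,16r_j))>\theta s_j^2\}&\le C\theta^{-1}\nu(U_{j-5}),\label{eq:cover}\\
\mu\{y\in U_N:M(y,5r_j)<\theta s_j^2\}&\le\theta\lambda_j^2|U_{j-1}| .\notag
\end{align}
Put $X_j=\lambda_j^{1/2}s_j^{-2}\int_{B(y,16r_j)}|D^2f|^{3/2}\dA$. Averaging over $j$ and using \eqref{eq:max}, we get
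\begin{equation}\label{eq:tight}
\PP(X_j>\Lambda)\le\frac C{\eps\Lambda}+o(1),\qquad
\PP\bigl(M(y,5r_j)<\theta s_j^2\bigr)\le\frac{C\theta}\eps+o(1).
\end{equation}

\step{Step 2: steady pairs.}
By \eqref{eq:max} there is $2\le j_0\le\sqrt N$ with $\lambda_{j_0}^2|U_{j_0-1}|\le CK/\sqrt N=o(N)$. For an integer $L$, let $O$ be the union of the disks $B(g(y),4Ls_{j_0}(y))$ over $y\in U_{j_0+1}$. Vitali's lemma in the $z$-plane gives $|O|\le CL^2\lambda_{j_0}^2|U_{j_0-1}|$. Apply Lemma~\ref{lem:jump}, and let $L\to\infty$ so slowly that $L=o(N)$ and $L\int_O\mathfrak n\dA=o(N)$.

For $j>j_0+L$, call $(y,j)$ \emph{steady} if $y\in U_{j+L+1}$ and the scales $s_{j-L}(y)$ and $s_{j+L}(y)$ lie in the same interval of the partition at $\zeta=g(y)$. Let $Z_j$ be the set of $y\in U_{j-L}$ for which $(y,j)$ is not steady. By \eqref{eq:hodo},
\[
\sum_j\mu(Z_j)\le2L+1+4L\int_O\mathfrak n\dA=o(N).
\]
Thus $(y,j)$ is steady with probability $1-o(1)$. By \eqref{eq:cover}, $s_j^{-2}\mu(Z_j\cap B(y,16r_j))\to0$ in probability.

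\step{Step 3: the interval of a steady pair is flat with probability $o(1)$.}
Otherwise, by \eqref{eq:tight}, we can choose steady pairs with flat intervals for which $X_j$ is bounded, $M(y,5r_j)\ge\theta s_j^2$ with a fixed $\theta>0$, and $\mu(Z_j\cap B(y,16r_j))=o(s_j^2)$. Rescale so that $y=0$ and $r_j=\lambda_j=1$. Then $\osc(0,r)\le r$ for $r\ge1$. We may assume that the slopes $A_n$ converge to $A$ and that, after subtracting affine maps, the solutions converge weakly in $W^{2,3/2}(B(0,16))$ to a map $f_\infty$. By Lemma~\ref{lem:linear}, their masses converge to $|\LL_A(D^2f_\infty)|^2\dA$, which is not zero on $B(0,6)$. Fix a square $P_0\subset B(0,7)$ of side at most $1$ with
\begin{equation}\label{eq:nonzero}
\int_{P_0}\LL_A(D^2f_\infty)\dA\ne0 .
\end{equation}

Every $y'\in B(0,12)\setminus Z_j$ satisfies
\begin{equation}\label{eq:flatnear}
\diam(h-A_ng)(B(y',r))\le CL^{-1}\osc(y',r)\qquad\text{for }r_{j+L}(y')\le r\le20 .
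\end{equation}
Indeed, $\osc(y',20)\in[1,32]$, so $r_{j-L}(y')\ge20$, and all the scales $\osc(y',r)$ in question lie in one interval. If that interval is short, they are at least $\frac12$, and \eqref{eq:flatnear} follows from flatness at $g(0)$. If it is flat, comparison at the scale $\osc(y',20)$ shows that its slope is within $C/L$ of $A_n$.

Fix a large $\Lambda$ and a small $\delta$. Select the maximal dyadic subsquares $P$ of $P_0$ that satisfy at least one of the conditions
\[
\text{(i) }\int_{7P}|D^2f|^{3/2}\dA>\Lambda|P|,\qquad
\text{(ii) }\mu(3P\cap Z_j)>\delta|P|,\qquad
\text{(iii) }\mu(3P)\le2\delta|P| .
\]
For large $n$, the square $P_0$ is not selected. If (i) fails for a square $Q$ and all its ancestors, then \eqref{eq:osc} gives $\osc(y',r)\le C'r$ for all $y'\in3Q$ and all $r$ at least half the side of $Q$. Here $C'$ depends only on $\Lambda$ and $P_0$. For large $n$ we have $C'<2^L=\lambda_{j+L}$, so $r_{j+L}(y')$ is at most half the side of $Q$.

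The selected squares cover almost all of $P_0$. Indeed, almost every uncovered point lies outside $Z_j$, by Lebesgue's theorem and the failure of (ii) and (iii). It then has $r_{j+L}>0$, contrary to the preceding remark.

The squares of types (i) and (ii) have total area at most $C''/\Lambda+o(1)$, where $C''$ is independent of $\Lambda$ and $\delta$. By H\"older's inequality, the integral of $|D^2f|$ over them is $O(\Lambda^{-1/3})+o(1)$. Let $P$ be a selected square of type (iii), with parent $Q$. Then $3Q$ contains a point $y'\notin Z_j$. By \eqref{eq:flatnear}, the oscillation of $h-Ag$ on $3P$ is $o(1)$ times the side of $P$. After rescaling $P$ to unit size with the Hessian unchanged, the hypotheses of Lemma~\ref{lem:linear} hold on $3P$ along subsequences. Applying that lemma to a worst square for each $n$, we obtain
\[
\Bigl|\int_P\LL_A(D^2f)\dA\Bigr|\le\bigl(\sqrt{2\delta}+o(1)\bigr)|P|
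\]
uniformly in $P$. Summing and letting $n\to\infty$, $\Lambda\to\infty$ and $\delta\to0$ contradicts \eqref{eq:nonzero}.

\step{Step 4: the mass is close to an atom.}
We now know that, with probability $1-o(1)$,
\begin{equation}\label{eq:short}
s_{j-L}(y)\le2s_{j+L}(y).
\end{equation}
Fix an integer $d$ and put $\psi_j=\min\{1,\,s_j^{-2}(M(y,r_{j-d})-M(y,r_{j+d}))\}$. Divide the levels into blocks of length $\lfloor L/2\rfloor$. If a block contains a level satisfying \eqref{eq:short}, the sum of $\psi_j$ over it is at most $Cd$, by telescoping and \eqref{eq:hodo}. Hence $\psi_j\to0$ in probability. In particular, for every fixed $d$,
\begin{equation}\label{eq:atom}
s_j^{-2}\bigl(M(y,2^dr_j)-M(y,2^{-d}r_j)\bigr)\to0\quad\text{in probability}.
\end{equation}

\step{Step 5: the atoms are conical.}
We choose $\theta$, $\Lambda$, $m_0$ and $d$ in this order, depending only on $\eps$. Put $M_*=M(y,5r_j)$. Call a radius $r\in[2^{-d}r_j,r_j]$ \emph{tame} if the $L^{3/2}(\dd\vartheta)$ norm of $r\TT$ on $\partial B(y,r)$ is at most $\Lambda s_j$. Call $(y,j)$ \emph{good} if \eqref{eq:short} holds,
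\[
M_*\ge\theta s_j^2,\qquad M(y,\eps2^{-d}r_j)\ge(1-\eps)M_*,
\]
and the tame radii fill all but a fraction $\eps$ of the interval with respect to $\dd r/r$. Under \eqref{eq:short}, $r_{j+i}$ is within a factor $2$ of $2^{-i}r_j$ for $0\le i\le d$. So the radii in $[2^{-i-1}r_j,2^{-i}r_j]$ that are not tame have measure at most $\min\{1,CX_{j+i}\Lambda^{-3/2}\}$. By \eqref{eq:tight} and \eqref{eq:atom}, we can fix $\theta$ and $\Lambda$, independently of $d$, so that a pair is good with probability at least $1-3\eps$ for large $n$.

Take a good pair and use the expansion \eqref{eq:gh} with center $y$. Put $Y=2\pi\sum_{|m|\le m_0}(m^2-1)|\phi_m|^2$, so that $|Y|\le Cs_j^2$ for $r\le r_j$. A direct computation gives
\[
\Xi:=2r^2\|\Pi\TT\|^2+Y'=2\pi\sum_{|m|\le m_0}\bigl((m^2+1)|\phi_m'|^2+(m^2-1)^2|\phi_m|^2\bigr)\ge0 .
\]
Let $M_0$ be the part of the sum \eqref{eq:mass} with $|m|\le m_0$. Since $m^2-1-\frac32m=(m-2)(m+\frac12)$, we have
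\[
\Xi\ge6M_0+c\Delta,\qquad
\Delta=\sum_{|m|\le m_0}(1+m^2)|\phi_m'|^2+\sum_{|m|\le m_0,\ m\ne\pm1,2}(1+m^4)|\phi_m|^2 .
\]
On a tame circle, the Hausdorff--Young inequality shows that the modes $|m|>m_0$ contribute at most $Cm_0^{-1/3}\Lambda s_j$ to $(g,h)$ in the supremum norm, and at most $Cm_0^{-2/3}\Lambda^2s_j^2$ to \eqref{eq:mass}. Choose $m_0$ so that these are at most $\eps M_*^{1/2}$ and $\eps M_*$. Then $M_0\ge(1-2\eps)M_*$. If also $\Delta\le c\eps^{1/2}M_*$ with $c$ small, then $|\phi_2|^2\ge cM_*$ by \eqref{eq:mass}, and $B(y,r)$ is $\eps^{1/4}$-conical by \eqref{eq:gh}.

Let $\chi=0$ if some $B(y,r)$ with $2^{-d}r_j\le r\le r_j$ is $\eps^{1/4}$-conical, and $\chi=1$ otherwise. We have shown that
\[
\int_{2^{-d}r_j}^{r_j}2r^2\|\Pi\TT\|^2\frac{\dd r}r\ge d\log2\,\bigl(6-C\eps+c\eps^{1/2}\chi\bigr)M_*-C\theta^{-1}M_* .
\]
On these circles $|\Pi\TT|\le C_{m_0}s_j/r\le C_{m_0}\lambda_{j+d}$. Write $\|\Pi\TT\|^2=\langle\Pi\TT,\TT\rangle$ and split the integral into its parts inside and outside $U_{j+d}$. This bounds the left side by
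\[
\int_{B(y,r_j)\setminus U_{j+d}}|D^2f|^2\dA+C_{m_0}\lambda_{j+d}\int_{B(y,r_j)\cap U_{j+d}}|D^2f|\dA .
\]

For each $j$, choose good points whose disks $B(y,r_j)\subset U_{j-1}$ are disjoint and whose fivefold dilates cover all good points. Let $a_j$ be the sum of their $M_*$, and $a_j'$ the sum of their $\chi M_*$. Then $a_j\le1+2\eps$, and the average of $a_j$ over $j$ is at least $1-C\eps$. Summing over the chosen disks gives
\begin{multline*}
d\log2\,\bigl((6-C\eps)a_j+c\eps^{1/2}a_j'\bigr)-C\theta^{-1}\\
\le\int_{U_{j-1}\setminus U_{j+d}}|D^2f|^2\dA+C_{m_0}\lambda_{j+d}\int_{U_{j+d}}|D^2f|\dA .
\end{multline*}
By \eqref{eq:budget} and \eqref{eq:max}, the average of the right side over $j\le N-d$ is at most $(d+1)(6\log2+o(1))+C_{m_0}/\eps$. For large $d$, it follows that the average of $a_j'$ is at most $C\eps^{1/2}$. Hence $a_j-a_j'\ge1-C\eps^{1/2}$ for some $j\le N-d$. For this $j$, take one conical disk around each chosen point with $\chi=0$. These disks satisfy \eqref{eq:levels} with $\lambda'=\lambda_{j+d}$, because their oscillations lie between $s_j/2$ and $s_j$. The other assertions follow from goodness.
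\end{proof}

The conclusion is uniform over any collection of data that are uniformly almost extremal, since one may apply it to a worst member for each $n$.

\subsection{Decay around one center}\label{sec:center}

\begin{proof}[Proof of Proposition~\ref{prop:V}]
We derive a contradiction from $V\to\infty$.

\step{Step 1: reduction to one cone.}
Apply Proposition~\ref{prop:cones} to almost extremal data. Let $E'$ be the part of $E$ outside all the disks $\frac1{128}B_i$, and put $\lambda''=300\lambda'$. If $x\in E'$ and $B(x,r)$ meets $\frac1{256}B_i$, then $r\ge\rho_i/256$ and $B(x,r)\subset B(y_i,258r)$. By \eqref{eq:levels}, this cannot happen for $r=r_{\lambda''}(x)$. So $U_{\lambda''}(E')$ avoids these smaller disks and has mass $o(\mu(U_\lambda(E)))$. By \eqref{eq:V}, $\mu(E')=o(\mu(E))$. Hence, for some $i$,
\[
t^\sigma\mu(E\cap\tfrac1{128}B_i)\ge(1-o(1))V\lambda^\sigma\mu(B_i).
\]
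Rescale so that $B_i=B(0,8)$ and $\mu(B_i)=1$, and replace $E$ by $E\cap B(0,\frac1{16})$. Now $f$ is normalized, $B(0,8)$ is $o(1)$-conical, and $\osc(0,8)\le2$. By \eqref{eq:levels}, $e^{-o(K)}\le\lambda\le C$. Thus
\begin{equation}\label{eq:start}
t\le C\tau,\qquad t^\sigma\mu(E)\ge(1-o(1))V,\qquad M(0,r)\to1\quad\text{for every fixed }r\in(0,8].
\end{equation}

\step{Step 2: choice of the center.}
Put $\ell_0=K^{1/3}$ and $\ell_1=\lfloor K^{1/2}\rfloor$, and define $r_*$ by $4^{\ell_1}r_*^{\gamma-1}=t$. Since $t^\sigma\to\infty$, we have $r_*\to0$. For $x\in B(0,1)$ let
\[
\varrho(x)=\sup\bigl(\{r_*\}\cup\{r\le1:M(x,r)\le\tfrac34r^{2\gamma}\}\bigr).
\]
Choose $z_0$ with $\varrho:=\varrho(z_0)\le2\inf_x\varrho(x)$. By \eqref{eq:start}, $\varrho\to0$ and $z_0\to0$, so $E\subset B(z_0,\frac18)$. From now on $r=|z-z_0|$, and $a$, $\TT$, $\TT_0$ and $\sk$ refer to the center $z_0$. By \eqref{eq:F1},
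\begin{equation}\label{eq:quarter}
M(z_0,r)\ge\tfrac34r^{2\gamma}\quad(\varrho\le r\le1),\qquad
\int_{2\varrho<r<1}r^{-2\gamma}\sk\dA\le\tfrac14+o(1).
\end{equation}

Put $R_0=1$, and let $R_1>\dots>R_I$ be those numbers $e^{-(i+\alpha)\ell_0}$, $i\ge1$, that exceed $100\varrho$. We allow $I=0$. In all cases $100\varrho<R_I\le e^{3\ell_0}\varrho$. By averaging, we can choose $\alpha\in[0,1)$ so that
\begin{equation}\label{eq:cuts}
\sum_{i=1}^I\int_{R_i/16<r<16R_i}r^{-2\gamma}\sk\dA=o(1).
\end{equation}
Let $E_i=E\cap\{8R_{i+1}\le r<R_i/8\}$ for $i<I$, and $E_I=E\cap B(z_0,R_I/8)$. The rest of $E$ lies in the gaps $\{R_i/8\le r<8R_i\}$, $1\le i\le I$.

\step{Step 3: the estimate on an annulus.}
Let $E'=E\cap\{\alpha'\le r<\beta'\}$ be one of the sets $E_i$ with $i<I$, or the part of $E$ in a gap. Put $\mathcal A=\{\alpha'/2<r<2\beta'\}$, $S=\int_{\mathcal A}\sk\dA$ and $\Lambda=2^{\ell_1}(\alpha')^{\gamma-1}$. The bound $\osc(z_0,r)\le Cr^\gamma$ shows that $r_\Lambda(x)\le|x-z_0|/2$ on $E'$, so $U_\Lambda(E')\subset\mathcal A$. On $\mathcal A$ we have $a\le C2^{-\ell_1}\Lambda$. By \eqref{eq:coerc} and \eqref{eq:F3}, $|D^2f|^2\le CK\sk$ wherever $|D^2f|>c\Lambda$ in $\mathcal A$. Hence \eqref{eq:max} provides a level $\Lambda'=2^j\Lambda$ with $1\le j\le\ell_1$ such that $\UU'=U_{\Lambda'}(E')$ satisfies
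\[
(\Lambda')^2|\UU'|+\Lambda'\int_{\UU'}|D^2f|\dA\le CKS/\ell_1 .
\]
By Lemma~\ref{lem:stop}, $\int_{\UU'}J_g\dA=|g(\UU')|\le C(\Lambda')^2|\UU'|$. Therefore
\begin{equation}\label{eq:errors}
\kappa\int_{\UU'}J_g\dA+K\int_{\UU'}a(|D^2f|+a)\dA=o(1)\,S .
\end{equation}
Also $(\Lambda')^\sigma=(1+o(1))r^{-2\gamma}$ on $\mathcal A$, and $t/\tau\le\Lambda'\le t$. So \eqref{eq:V} and \eqref{eq:F2} give
\begin{equation}\label{eq:annulus}
V^{-1}t^\sigma\mu(E')\le(\Lambda')^\sigma\mu(\UU')
\le\int_{\UU'}r^{-2\gamma}\sk\dA+o(1)\int_{\mathcal A}r^{-2\gamma}\sk\dA,
\end{equation}
uniformly over the annuli. By \eqref{eq:cuts}, the gaps contribute $o(1)$ in total.

For $E'=E_i$ denote $\Lambda'$ and $\UU'$ by $\Lambda_i$ and $\UU_i$. Put also $\Lambda_I=2^{\ell_1}R_I^{\gamma-1}$ and $\UU_I=U_{\Lambda_I}(E_I)$, which lies in $B(z_0,R_I/2)$. The sets $\UU_0,\dots,\UU_I$ are disjoint. Write $\UU=\bigcup_{i<I}\UU_i$ and $\RR=\{R_I<r<1\}$.

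\step{Step 4: equality.}
If $\varrho\le4r_*$, then $t^\sigma\mu(E_I)\le Ct^\sigma R_I^{2\gamma}\le C$. With \eqref{eq:quarter} and \eqref{eq:annulus} this gives $t^\sigma\mu(E)\le C+(\frac14+o(1))V$, contrary to \eqref{eq:start}. So $\varrho>4r_*$.

By \eqref{eq:start}, \eqref{eq:V}, \eqref{eq:annulus} and \eqref{eq:F1},
\begin{align*}
1-o(1)&\le V^{-1}\sum_{i\le I}t^\sigma\mu(E_i)\le\sum_{i\le I}\Lambda_i^\sigma\mu(\UU_i)
\le\int_\UU r^{-2\gamma}\sk\dA+R_I^{-2\gamma}\mu(\UU_I)+o(1)\\
&\le\int_\RR r^{-2\gamma}\sk\dA+R_I^{-2\gamma}M(z_0,R_I/2)+o(1)\le1+o(1).
\end{align*}
All these inequalities are therefore equalities up to $o(1)$. In particular,
\begin{equation}\label{eq:nowaste}
\int_{\RR\setminus\UU}r^{-2\gamma}\sk\dA=o(1),\qquad
R_I^{-2\gamma}\mu\bigl(B(z_0,R_I)\setminus\UU_I\bigr)=o(1).
\end{equation}
For the annulus $R_I/2\le r\le R_I$ we used \eqref{eq:cuts} and \eqref{eq:F3}, or \eqref{eq:start} if $I=0$.

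Define the \emph{weight} of a subset $G$ of $\UU_i$ to be $R_i^{-2\gamma}\mu(G)$. The sets $\UU_i$ have total weight $1+o(1)$. Apart from indices of total weight $o(1)$, the data $(f,E_i,\Lambda_i,t)$ are uniformly almost extremal. Proposition~\ref{prop:cones} thus gives disjoint $o(1)$-conical disks in the sets $\UU_i$, of total weight $1-o(1)$. Let $\GG$ be the family of the corresponding disjoint $o(1)$-round disks $D(B)$.

Call a conical disk \emph{secondary} if its weight is at most $\frac35$. By \eqref{eq:quarter}, at most one disk is not secondary, and it lies in $\UU_I$. We claim that such a disk $B(y,\rho)$ has weight at most $\frac78$. By \eqref{eq:levels}, $\rho\le CR_I^\gamma/\Lambda_I\le\varrho/100$. If its weight exceeded $\frac78$, then \eqref{eq:F1} with center $y$ would give $M(y,r')>\frac34(r')^{2\gamma}$ for $4\rho<r'\le1$. Then $\varrho(y)\le\max\{r_*,4\rho\}<\varrho/2$, contrary to the choice of $z_0$. Hence the secondary disks have total weight at least $\frac18-o(1)$.

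\step{Step 5: regular circles.}
Put $\XX=|\TT-\TT_0|\,1_{\{|\TT-\TT_0|>\delta a\}}$. For fixed $\delta>0$ we have
\begin{equation}\label{eq:X}
\kappa\int_\RR r^{-2\gamma}a\XX\dA=o(1).
\end{equation}
Off $\UU$ this follows from \eqref{eq:F3} and \eqref{eq:nowaste}, and on $\UU$ it follows from \eqref{eq:errors}. Let $\delta\to0$ so slowly that the left side of \eqref{eq:X} is $o(\delta)$. Call a radius in $(R_I,1)$ \emph{regular} if $g$ and $h$ are absolutely continuous on its circle and $\int\XX\,\dd\vartheta\le\delta a$ there. The other radii have total measure $o(K)$ with respect to $\dd r/r$. For regular $r$ we have $\int|\TT-\TT_0|\,\dd\vartheta=o(a)$, while $\osc(z_0,r)\ge cr^\gamma$ by \eqref{eq:quarter}. Hence $c\le|b_2|\le C$, and $B(z_0,r)$ is $o(1)$-conical.

Let $\RR_{\rm reg}$ be the union of the regular circles. Let $Z$ be the set of points of $B(0,8)\setminus(\RR\setminus\UU)$ that $g$ does not map into $\bigcup\GG$. Define
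\[
\dd\nu=1_Z\,\dd\mu+\bigl(\sk\,1_{\RR\setminus\UU}+\kappa a\XX\,1_\RR+\kappa a^2\,1_{\RR\setminus\RR_{\rm reg}}\bigr)\dA .
\]
By Step 4, \eqref{eq:start} and \eqref{eq:X},
\begin{equation}\label{eq:nu}
\int\max\{r,R_I\}^{-2\gamma}\,\dd\nu=o(1).
\end{equation}
By \eqref{eq:F3}, every Borel set $G\subset B(0,8)$ satisfies
\begin{equation}\label{eq:outside}
\int_{g(G)\setminus\bigcup\GG}\mm\dA\le C\nu(G)+C\kappa\int_{G\cap\RR_{\rm reg}}a^2\dA .
\end{equation}
We finish by contradicting Lemma~\ref{lem:waste} in each of two cases.

\step{Step 6: some secondary disk $B\subset\UU_i$ has weight bounded below.}
Choose $\ell=o(K)$ larger than $3\ell_0$ and than the measure of the radii that are not regular. Let $B^+=B(z_0,r^+)$ with $r^+\in[R_i,e^\ell R_i]$ regular, or $B^+=B(0,8)$ if $e^\ell R_i\ge1$. If $i<I$ and $e^{-\ell}R_{i+1}>R_I$, let $B^-=B(z_0,r^-)$ with $r^-\in[e^{-\ell}R_{i+1},R_{i+1}]$ regular. Otherwise let $B^-=\emptyset$. For $G=B^+\setminus B^-$, the right side of \eqref{eq:outside} is $o(R_i^{2\gamma})$.

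Rescale the $\zeta$-plane by $R_i^{-\gamma}$ and translate. The sets $g(B^+)$, $g(B^-)$ and $D(B)$ converge to disks $D^+$, $D^-$ and $D_0$, where $D^-$ may be empty and $D_0\subset D^+\setminus D^-$. We have $D_0\ne D^+$, since $R_i^{-2\gamma}\mu(B^+)\ge\frac34-o(1)$ and $B$ has weight at most $\frac35$. So $\partial D_0$ meets $O=D^+\setminus\overline{D^-}$, contrary to Lemma~\ref{lem:waste}.

\step{Step 7: all secondary disks have weight $o(1)$.}
Put $B^0=B(0,8)$ and $r^{(0)}=1$. Choose regular radii $r^{(1)}>\dots>r^{(l_*)}$ with $r^{(l)}/r^{(l+1)}\in[e^K,e^{2K}]$ and $r^{(l_*)}\le e^{2K}R_I$, allowing $l_*=0$. Put $B^l=B(z_0,r^{(l)})$ for $1\le l\le l_*$, and $B^l=\emptyset$ for $l>l_*$. These disks are $o(1)$-conical, and their masses lie between $\frac34(r^{(l)})^{2\gamma}$ and $(1+o(1))(r^{(l)})^{2\gamma}$. By Lemma~\ref{lem:straight}(c) and compactness, the curves $g(\partial B^l)$ and $g(\partial B^{l+1})$ are at distance at least $c(r^{(l)})^\gamma$.

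Let $D=B(\zeta_0,d)$ be the round disk of a secondary disk, with $\zeta_0\in g(B^l\setminus B^{l+1})$. Then $d=o((r^{(l)})^\gamma)$. Discard the disks for which $200D\not\subset g(B^0)$. They lie within $o(1)$ of the almost circular curve $g(\partial B^0)$, so they have total weight $o(1)$. For the others, $200D\subset g(B^{l-1}\setminus B^{l+2})$, where $B^{-1}=B^0$. On $B^{l-1}\setminus B^{l+2}$ the function $\max\{r,R_I\}^{-2\gamma}$ is comparable to $(r^{(l)})^{-2\gamma}$.

Let $\eta\to0$ be a positive upper bound for the left side of \eqref{eq:nu}. By Vitali's lemma, applied for each $l$, the disks with $\nu(g^{-1}(200D))>\eta^{1/2}d^2$ have total weight at most $C\eta^{1/2}$. The total weight is at least $\frac18-o(1)$, so we can fix a disk with
\begin{equation}\label{eq:chosen}
\nu(g^{-1}(200D))=o(d^2).
\end{equation}

It remains to bound the last term in \eqref{eq:outside} for $G=g^{-1}(2D)$. Let $z\in G$ lie on a regular circle. Both components of $\TT_0$ have modulus $(1+o(1))\beta$ on this circle, where $\beta=\frac32|b_2|a$ is comparable to $a$. Consider the two arcs of length $100d/\beta$ starting at $z$. This length is $o(r)$, so $\TT_0$ is constant on them up to $o(a)$. Suppose that the integral of $\XX$ over each arc were at most $d/20$. Since $|\TT-\TT_0|\le\XX+\delta a$, the images of $z$ and of the two endpoints under $g$ would satisfy the hypothesis of Lemma~\ref{lem:straight}(a). This is impossible because $D$ is $o(1)$-round.

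So one of the arcs has an initial piece on which $\XX$ has integral exactly $d/20$. The image of this piece under $g$ lies in $200D$. By Fubini's theorem, on each regular circle $\Gamma$,
\[
a\cdot\operatorname{length}(G\cap\Gamma)\le C\int_{\Gamma\cap g^{-1}(200D)}\XX\,|\dd z| .
\]
Multiplying by $\kappa a$ and integrating in $r$ gives $\kappa\int_{G\cap\RR_{\rm reg}}a^2\dA\le C\nu(g^{-1}(200D))$. By \eqref{eq:outside} and \eqref{eq:chosen},
\[
\int_{2D\setminus\bigcup\GG}\mm\dA=o(d^2).
\]
After rescaling $D$ to the unit disk, this contradicts Lemma~\ref{lem:waste} with $O=B(0,2)$.
\end{proof}

\subsection{The endpoint estimate and the elliptic equation}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
To prove \eqref{eq:weak}, we may assume that $x=0$ and $R=1$. Put $\lambda=\osc(0,8)$. For $t\ge\lambda$, let $E$ be the set of points of $B(0,1)$ at which $g$ is differentiable and $\|Dg\|>t$. By \eqref{eq:coerc}, Proposition~\ref{prop:V} and \eqref{eq:hodo},
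\[
t^2|E|\le CK\mu(E)\le CK(\lambda/t)^\sigma\lambda^2 .
\]
For $t<\lambda$ the resulting bound on $|E|$ is trivial. Since $|D^2f|\le C\|Dg\|$, this proves \eqref{eq:weak}.

If $g$ is constant, then $f$ is affine. Otherwise $g$ is locally injective outside a discrete set of branch points. Near a branch point $x$, Sto\"{\i}low's factorization \cite{AIM} gives $g-g(x)=\chi^n$, where $n\ge2$ and $\chi$ is $K$-quasiconformal. Hence $\osc(x,r)=O(r^{2/K})$. By quasisymmetry, there is $\delta>0$ such that $g$ is injective on $B(z,\delta|z-x|)$ for $z\ne x$ near $x$. Cover the annulus $r\le|z-x|\le2r$ by a bounded number of disks to which \eqref{eq:weak} applies. Its contribution to $t^{p_*}|\{|D^2f|>t\}|$ is
\[
O\bigl(r^{2-p_*+2p_*/K}\bigr)=O\bigl(r^{p_*(2/K-\gamma)}\bigr).
\]
Since $2/K>\gamma$, these contributions are summable over dyadic $r$. Thus $D^2f\in L^{p_*,\infty}_{\loc}$. The solution $f_\gamma$ of \cite[Remark 15]{ACFJK} does not belong to $W^{2,p_*}$ near the origin.
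\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By \cite[Theorem 5]{ACFJK} and its proof, $u$ is locally the real part of a solution of \eqref{eq:aut} with the same $K$. Apply Theorems~\ref{thm:main} and~\ref{thm:beyond}. The function $\Rea f_\gamma$ solves an equation in this class \cite[proof of Corollary 1.3]{HZ}, and its Hessian is not in $L^{p_*}$ near the origin.
\end{proof}

\subsection{Integrability beyond Astala's exponent}\label{sec:beyond}
For a linear map $Az=a_+z+a_-\bar z$ and $p\ge2$ put
\[
B_p(A)=\bigl(|a_+|-(p-1)|a_-|\bigr)\bigl(|a_+|+|a_-|\bigr)^{p-1}.
\]
By \cite[Corollary 2]{Agazzi} and density, $\int B_p(D\varphi)\dA\le0$ for every compactly supported $\varphi\in W^{1,p}(\C,\C)$. By a change of variables, the same holds with $D\varphi$ composed on the right with any fixed invertible linear map.

\begin{proof}[Proof of Theorem~\ref{thm:beyond}]
For a Hessian $H=(u,v,w)$ and a unit vector $e$, define the linear maps
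\[
H_0z=uz+v\bar z,\qquad H_ez=(eu+\bar ev)z+(ev+\bar ew)\bar z,\qquad S_ez=z-\tau e^2\bar z,
\]
where $\tau>0$ is small. If $H=D^2f$, the first two are the differentials of $f_z$ and $\partial_ef$. Put
\[
\Psi_p(H)=\int_{|e|=1}B_p(H_e\circ S_e)\,|\dd e|,\qquad \Phi_p(H)=B_p(H_0)+\delta\Psi_p(H),
\]
with $\delta>0$. Then $\int\Phi_p(D^2\varphi)\dA\le0$ for compactly supported $\varphi\in W^{2,p}$.

Let $\mathcal K$ be the compact set of Hessians of norm one that satisfy \eqref{eq:dir}. On $\mathcal K$ we have $u\ne0$ and $|v|\le k|u|$, and equality forces $w=v^2/u$ \cite[Lemmas 9 and 11]{ACFJK}. Since $p_K-1=1/k$, it follows that $B_{p_K}(H_0)\ge0$ on $\mathcal K$. Equality holds only if $v=\alpha u$ and $w=\alpha^2u$ with $|\alpha|=k$. In that case $H_ez=u(e+\alpha\bar e)(z+\alpha\bar z)$. Put $\omega=\Rea(\alpha\bar e^2)$. Expanding in $\tau$ gives
\[
B_{p_K}(H_e\circ S_e)=|u|^{p_K}(1+k^2+2\omega)^{p_K/2}\bigl(\tau(k^{-2}-1)(1+k)^{p_K-1}\omega+O(\tau^2)\bigr).
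\]
The function $\omega$ has mean zero on the circle, and the factor $(1+k^2+2\omega)^{p_K/2}$ is strictly increasing in $\omega$. Hence, for a small $\tau$, we have $\Psi_{p_K}>0$ on the zero set of $B_{p_K}(H_0)$ in $\mathcal K$. By compactness we can fix $\delta$ so that $\Phi_p\ge c_k>0$ on $\mathcal K$ for all $p$ close to $p_K$.

For such $p<p_K$, Astala's theorem gives $f\in W^{2,p}_{\loc}$. Take $\varphi=\chi(f-l)$, where $\chi$ is a cutoff for a disk $B$ supported in $2B\Subset\Omega$, and $l$ is the affine map for which $f-l$ and its gradient have mean zero on $2B$. The function $\Phi_p$ is locally Lipschitz and homogeneous of degree $p$. So Young's inequality and the Sobolev--Poincar\'e inequality give
\[
\Bigl(\frac1{|B|}\int_B|D^2f|^p\dA\Bigr)^{1/p}\le C_k\Bigl(\frac1{|B|}\int_{2B}|D^2f|^2\dA\Bigr)^{1/2},
\]
with $C_k$ independent of $p$. Letting $p\uparrow p_K$ gives the same inequality for $p=p_K$. Gehring's lemma \cite[Chapter V]{Giaquinta} now yields an exponent $p>p_K$ depending only on $k$.
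\end{proof}

\subsection{The Besov estimate}\label{sec:besov}
In this section $K>1$ is arbitrary and all constants depend on $k$. By Proposition~\ref{prop:HZ}, for each center $x$ there is a function $\mathfrak e\ge0$ such that, with $r=|z-x|$,
\begin{equation}\label{eq:stab}
|D^2f|^2\le CW(x,r)r^{2\gamma-2}+\mathfrak e,\qquad
\int_{r_1<r<r_2}r^{-2\gamma}\mathfrak e\dA\le C\bigl(W(x,r_2)-W(x,r_1)\bigr).
\end{equation}
Indeed, one may take $\mathfrak e=C(|\TT-\TT_0|^2+r^{2\gamma-2}\DD)$. In particular, $\int_{B(x,r)}|D^2f|^2\dA\le Cr^{2\gamma}W(x,r)$.

\begin{lemma}\label{lem:count}
There are $q$ and $C_0$ with the following property. Let $0<\rho\le R$, and let $X$ be a $\rho$-separated set of diameter at most $R$. If $B(x,8R)\Subset\Omega$ and $1\le W(x,\rho)\le W(x,8R)\le A$ for all $x\in X$, then $\#X\le C_0A^q$.
\end{lemma}

\begin{proof}
Let $n(A)$ be the supremum of $\#X$ over all solutions and all such $\rho$, $R$ and $X$. Then $n(A)=0$ for $A<1$. Fix a small $\eta>0$, and put $\theta=1-\eta$ and $L=\eta^{-1/2}$. For $x\in X$ let
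\[
r_x=\sup\bigl(\{\rho\}\cup\{r\in[\rho,8R]:W(x,r)\le\theta A\}\bigr).
\]
Let $x_0$ minimize $r_x$, and put $r_0=r_{x_0}$. If $r_0\le8\rho$, the disk $B(x_0,Lr_0)$ contains at most $CL^2$ points of $X$. Otherwise $W(x,r_0)\le\theta A$ on $X$, and covering this disk by sets of diameter $r_0/8$ shows that it contains at most $CL^2n(\theta A)$ points.

The other points lie in annuli $R_j\le|x-x_0|<2R_j$, where $R_j=2^jLr_0\le R$. Put
\[
\eps_j^2=A^{-1}\bigl(W(x_0,4R_j)-W(x_0,R_j/2)\bigr)+(64\rho/R_j)^2 .
\]
Since $W(x_0,r)>\theta A$ for $r_0<r\le8R$, we have $\sum_j\eps_j^2\le C\eta$. Let $\rho_j=\eps_jR_j/8\ge8\rho$. For $x$ in the $j$th annulus, \eqref{eq:stab} with center $x_0$ gives
\[
W(x,\rho_j)\le C\rho_j^{-2\gamma}\int_{B(x,4\rho_j)}|D^2f|^2\dA\le C_1\eps_j^{2-2\gamma}A .
\]
The annulus is covered by $C\eps_j^{-2}$ sets of diameter $\rho_j/8$. Thus $\#X$ is at most
\[
CL^2\bigl(1+n(\theta A)\bigr)+C\sum_j\eps_j^{-2}\,n\bigl(C_1\eps_j^{2-2\gamma}A\bigr).
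\]
Fix $\eta$ so small that $C_1\eps_j^{2-2\gamma}\le\frac12\le\theta$. For $q\ge2/(1-\gamma)$ we then have $(C_1\eps_j^{2-2\gamma})^q\le C2^{-q}\eps_j^4$. If $n(A')\le C_0(A')^q$ for all $A'\le\theta A$, it follows that
\[
n(A)\le CL^2+C_0A^q\bigl(CL^2\theta^q+C2^{-q}\bigr).
\]
For large $q$ and $C_0$, this is at most $C_0A^q$ when $A\ge1$. Induction over the intervals $\theta^{-i}\le A<\theta^{-i-1}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:besov}]
Take $P_0=2q$. By subdividing the increment and covering $B(x,3R/2)$, it suffices to estimate the norm on a disk $B\subset B(x,\frac85R)$ of radius $R'=R/1000$, for $\rho=|e|\le R'$. Let $X$ be a maximal $\rho$-separated subset of $B$. By Proposition~\ref{prop:HZ},
\[
W(y,32R')\le A:=CR^{-2\gamma}\int_{B(x,2R)}|D^2f|^2\dA\qquad(y\in X).
\]
Split $X$ into a bounded number of $4\rho$-separated sets and apply Lemma~\ref{lem:count} to multiples of $f$. This shows that at most $C2^{iq}$ points of $X$ satisfy $W(y,4\rho)\ge2^{-i}A$. Hence $\sum_{y\in X}W(y,4\rho)^{P/2}\le C_{k,P}A^{P/2}$ for $P>2q$. For $z\in B(y,\rho)$, \eqref{eq:osc} and \eqref{eq:stab} give
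\[
|Df(z+e)-Df(z)|\le C\osc(y,2\rho)\le C\rho^\gamma W(y,4\rho)^{1/2}.
\]
Summing over $y$ yields $\int_B|Df(z+e)-Df(z)|^P\dA\le C_{k,P}\,\rho^{2+\gamma P}A^{P/2}$, as required. For $f_\gamma$, homogeneity shows that the disk $B(0,|e|)$ alone contributes a constant multiple of $|e|^{2+\gamma P}$. So the exponent is optimal.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agazzi}
A. Agazzi, K. Astala, R. Ba\~nuelos et al.,
Sharp higher integrability theory, Part I: The $L^p$-norm of the Beurling--Ahlfors transform,
preprint, arXiv:2609.28311, 2026.

\bibitem{Astala}
K. Astala, Area distortion of quasiconformal mappings,
\emph{Acta Math.} \textbf{173} (1994), 37--60.

\bibitem{ACFJK}
K. Astala, A. Clop, D. Faraco, J. J\"a\"askel\"ainen and A. Koski,
Improved H\"older regularity for strongly elliptic PDEs,
\emph{J. Math. Pures Appl.} \textbf{140} (2020), 230--258.

\bibitem{AFS}
K. Astala, D. Faraco and L. Sz\'ekelyhidi Jr.,
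Convex integration and the $L^p$ theory of elliptic equations,
\emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)} \textbf{7} (2008), 1--50.

\bibitem{AIM}
K. Astala, T. Iwaniec and G. Martin,
\emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane},
Princeton University Press, 2009.

\bibitem{AIPS}
K. Astala, T. Iwaniec, I. Prause and E. Saksman,
Burkholder integrals, Morrey's problem and quasiconformal mappings,
\emph{J. Amer. Math. Soc.} \textbf{25} (2012), 507--531.

\bibitem{BK}
A. Baernstein II and L. V. Kovalev,
On H\"older regularity for elliptic equations of non-divergence type in the plane,
\emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)} \textbf{4} (2005), 295--317.

\bibitem{CM}
L. Carleson and N. G. Makarov,
Some results connected with Brennan's conjecture,
\emph{Ark. Mat.} \textbf{32} (1994), 33--62.

\bibitem{Dor}
J. R. Dorronsoro, A characterization of potential spaces,
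\emph{Proc. Amer. Math. Soc.} \textbf{95} (1985), 21--31.

\bibitem{FJM}
G. Friesecke, R. D. James and S. M\"uller,
A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity,
\emph{Comm. Pure Appl. Math.} \textbf{55} (2002), 1461--1506.

\bibitem{Giaquinta}
M. Giaquinta,
\emph{Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems},
Princeton University Press, 1983.

\bibitem{HZ}
J. Huang and J.-F. Zhu,
Sharp H\"older regularity for autonomous Beltrami equations,
preprint, arXiv:2610.25702, 2026.

\bibitem{JSW}
R. L. Jones, A. Seeger and J. Wright,
Strong variational and jump inequalities in harmonic analysis,
\emph{Trans. Amer. Math. Soc.} \textbf{360} (2008), 6711--6742.

\bibitem{Martin}
G. J. Martin, Super regularity for Beltrami systems,
\emph{Ann. Fenn. Math.} \textbf{46} (2021), 59--65.

\bibitem{Morrey}
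C. B. Morrey Jr.,
On the solutions of quasi-linear elliptic partial differential equations,
\emph{Trans. Amer. Math. Soc.} \textbf{43} (1938), 126--166.

\bibitem{NV}
A. Naber and D. Valtorta,
Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps,
\emph{Ann. of Math. (2)} \textbf{185} (2017), 131--227.

\end{thebibliography}
\end{document}
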